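# Non-uniqueness of finite-energy solutions of the Poisson–Nernst–Planck system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-species Poisson–Nernst–Planck system is ill-posed in its energy space in every dimension $d\ge3$, provided the two mobilities are sufficiently different. We construct nonnegative, compactly supported data of finite free energy from which a continuum of solutions emanates. There is no forcing and no fixed background charge. Every solution is smooth for positive times, satisfies the energy equality from time zero, and is a Wasserstein gradient flow of the free energy. The data lie in $L^{d/2,\infty}$. This is sharp, since uniqueness holds in the same class of solutions for all data in $L^1\cap L^{d/2}$.

## 1. Introduction

Let $d\ge3$ and let $G$ be the fundamental solution of $-\Delta$ on $\mathbb R^d$. The Poisson–Nernst–Planck (PNP) system for a binary electrolyte is

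$$
\partial_tu=\Delta u-\nabla\cdot(uE),\qquad \partial_tv=\kappa\Delta v+\varepsilon\nabla\cdot(vE),\qquad E=-\nabla G*(u-v). \tag{1}
$$

Here $u,v\ge0$ are the normalized charge densities of ions with diffusivities $D_\pm$ and valences $\pm z_\pm$. The constant $\kappa=D_-/D_+$ is the ratio of diffusivities, and $\varepsilon=D_-z_-/(D_+z_+)$ is the ratio of mobilities. We assume throughout that

$$0<\varepsilon\le\kappa\le1 .$$

This includes equal valences ($\kappa=\varepsilon$) and equal diffusivities ($\kappa=1$).

The system is the gradient flow of the free energy

$$
\mathcal E=\int u\log u+\frac\kappa\varepsilon\int v\log v+\frac12\int|E|^2
$$

for the squared distance $W_2^2(u,u')+\varepsilon^{-1}W_2^2(v,v')$. Its dissipation is

$$
\mathcal D=\int u\,|\nabla\log u-E|^2+\varepsilon\int v\,\Big|\frac\kappa\varepsilon\nabla\log v+E\Big|^2 .
$$

Kinderlehrer, Monsaingeon and Xu [14] used this structure to construct global weak solutions. They treated $\kappa=\varepsilon=1$, with confining potentials and also with nonlinear diffusion. They left uniqueness open, citing the lack of regularity and of displacement convexity. We address the underlying question: does the PNP gradient flow determine the evolution of a finite-energy state?

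### Previous results

Global existence for two species is classical; see [3, 4, 8]. Global weak solutions exist for any number of species and arbitrary diffusivities [5]. For two species with arbitrary diffusivities and smooth data, global regularity in three dimensions holds even under coupling to Stokes flow [7].

The known uniqueness theorems require control at or above the critical scaling, which is that of $L^{d/2}$. They cover strong $L^p$ solutions [15], small data in critical spaces [12, 18], and Prodi–Serrin classes [9].

In the negative direction, Iwabuchi and Ogawa [10] showed that continuous dependence fails in certain Besov spaces. Luongo and Pappalettera [16] recently proved non-uniqueness below $L^{d/2}$, for $3\le d\le9$, for the Keller–Segel system, by spectral instability. That system is self-attractive and has finite-time blow-up. In contrast, (1) has a strictly convex energy, a maximum principle and global smooth solutions. To my knowledge, no example of non-uniqueness of nonnegative finite-energy solutions of (1) was known for any choice of coefficients.

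### Results

A **regular solution** is a nonnegative pair $u,v\in C([0,\infty);L^1)\cap L^\infty_{\rm loc}((0,\infty);L^\infty)$ that is smooth and solves (1) for $t>0$.

**Theorem 1.** *Let $d\ge3$. There exist $\varepsilon_0>0$ and compactly supported probability densities $u_0,v_0\in C^\infty(\mathbb R^d\setminus\{0\})$, with $u_0+v_0\le C|x|^{-2}$, such that the following holds. Whenever $0<\varepsilon\le\varepsilon_0$ and $\varepsilon\le\kappa\le1$, system (1) has a continuum of distinct regular solutions with data $(u_0,v_0)$. Each of them has these properties.*

*(a) $u+v\le C/(|x|^2+t)$, and $u,v\in C([0,\infty);L^p)$ for all $1\le p<d/2$.*

*(b) The initial energy is finite, and $\mathcal E(t)+\int_0^t\mathcal D=\mathcal E(0)$ for all $t\ge0$. The solution is a curve of maximal slope for $\mathcal E$ with respect to its local slope.*

*(c) It is a limit of solutions with nonnegative $C_c^\infty$ data, in $C([0,T];L^p)$ for all $T<\infty$ and $1\le p<d/2$.*

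Thus a unique solution is not selected by the energy equality, by the metric gradient-flow formulation, or by requiring approximability by smooth solutions. The integrability of the data cannot be improved:

**Theorem 2.** *For all $0<\varepsilon\le\kappa\le1$ and all nonnegative $u_0,v_0\in L^1\cap L^{d/2}$, there is exactly one regular solution.*

Theorem 1 is the main new result. Theorem 2 follows from standard methods and is included to show sharpness in the same class. For linear diffusion, [14] assumes data in $L^r$ with $r>2d/(d+1)$. If $d=3$, such data fall under Theorem 2. If $d\ge4$, they include the data of Theorem 1.

The proof of Theorem 1 needs a small mobility ratio. It does not decide uniqueness below $L^{d/2}$ when $\kappa=\varepsilon=1$. We also do not treat confinement or nonlinear diffusion.

### Idea of the proof

The slow species creates a nearly static potential containing infinitely many *switches*, of sizes $3^k$, $k\le0$. In each switch a long, dilute beam of the fast species runs into a saddle and then falls into one of two wells. The charge collected in one switch deflects the beam of the next larger switch, and so decides where that beam goes. One bit is passed in this way from arbitrarily small scales to scale one. Since there is no first switch, the data do not determine the bit.

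The general idea of building a self-similar circuit inside an evolution equation is due to Tao [17]. Unlike the approach to non-uniqueness of Jia and Šverák [11], ours needs no spectral information.

## 2. A priori estimates

It is convenient to insert a parameter $\nu\in(0,1]$:

$$
\partial_tu=\nu\Delta u-\nabla\cdot(uE),\qquad \partial_tv=\kappa\nu\Delta v+\varepsilon\nabla\cdot(vE),\qquad E=-\nabla G*(u-v). \tag{2}
$$

If $(u,v)$ solves (2), then $\nu^{-1}(u,v)(x,t/\nu)$ solves (1). Both systems are invariant under

$$
(u,v)\mapsto \ell^2(u,v)(\ell x,\ell^2t),\qquad E\mapsto \ell E(\ell x,\ell^2t). \tag{3}
$$

Since $\nabla\cdot E=u-v$, we have

$$
\partial_tu=\nu\Delta u-E\cdot\nabla u+u(v-u). \tag{4}
$$

Let $\mathcal X=L^1\cap L^{2d}$, so that $\|\nabla G*f\|_\infty\le C\|f\|_{\mathcal X}$. Duhamel's formula gives local existence, uniqueness and continuous dependence in $\mathcal X$. The solution continues while its $\mathcal X$-norm is bounded. This theory applies to any regular solution from any positive time on.

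A **smooth solution** will mean one with nonnegative $C_c^\infty$ data. It is nonnegative, Schwartz in $x$, and conserves both masses. The next lemma shows that it is global.

**Lemma 3.** *For $a>0$ let $m(a)=\int(u(0)-a)_++\int(v(0)-a)_+$. Every regular solution of (2) satisfies*

$$
\int(u(t)-a)_+\le m(a),\qquad \int(v(t)-a)_+\le m(a), \tag{5}
$$

$$
\|u(t)\|_\infty,\ \|v(t)\|_\infty\le a+C_d\,(\varepsilon\nu t)^{-d/2}m(a). \tag{6}
$$

*Proof.* First consider a smooth solution. For convex $\Phi$ with $\Phi(0)=0$, put $\Pi(s)=s\Phi'(s)-\Phi(s)$, which is nondecreasing. Integration by parts gives

$$
\begin{aligned}
\frac d{dt}\int\Phi(u)&=-\nu\int\Phi''(u)|\nabla u|^2-\int\Pi(u)(u-v),\\
\frac d{dt}\int\Phi(v)&=-\kappa\nu\int\Phi''(v)|\nabla v|^2+\varepsilon\int\Pi(v)(u-v).
\end{aligned}
$$

Let $\Phi$ approximate $(s-a)_+$, for which $\Pi=a\mathbf 1_{s>a}$. The locally Lipschitz functions $A=\int(u-a)_+$ and $B=\int(v-a)_+$ then satisfy $A'\le a(B-A)$ and $B'\le\varepsilon a(A-B)$. So $\max(A,B)$ is nonincreasing, which is (5). Taking $a$ large gives an $L^\infty$ bound, and hence global existence.

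Next use the classical two-species sign property $(\Pi(u)-\Pi(v))(u-v)\ge0$; compare [7]. In the time variable $\tau=\varepsilon\nu t$, it gives

$$
\frac d{d\tau}\int\big(\varepsilon\Phi(u)+\Phi(v)\big)\le-\int\big(\Phi''(u)|\nabla u|^2+\Phi''(v)|\nabla v|^2\big).
$$

Hence $J_p=\int\big(\varepsilon(u-a)_+^p+(v-a)_+^p\big)$ is nonincreasing for $p\ge1$, and $J_{2p}'\le-2T_p$, where

$$T_p=\|\nabla(u-a)_+^p\|_2^2+\|\nabla(v-a)_+^p\|_2^2 .$$

Nash's inequality and $\varepsilon\le\varepsilon^{4/(d+2)}$ give $J_{2p}\le C_dT_p^{d/(d+2)}J_p^{4/(d+2)}$. Integrating the resulting differential inequality,

$$J_{2p}(\tau_2)\le C_d(\tau_2-\tau_1)^{-d/2}J_p(\tau_1)^2 .$$

Iterate this with $p=2^j$ at the times $(1-2^{-j})\tau$. Taking $2^j$-th roots and letting $j\to\infty$ gives (6).

For a regular solution, approximate $(u(s),v(s))$ in $\mathcal X$ by $C_c^\infty$ data. This gives (5) and (6) with initial time $s>0$. Then let $s\to0$, using continuity in $L^1$. ∎

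We will use the identity

$$
\int u^q=q(q-1)\int_0^\infty a^{q-2}\int(u-a)_+\,dx\,da\qquad(q>1). \tag{7}
$$

**Lemma 4.** *Fix the coefficients. Consider a sequence of smooth solutions whose data converge in $L^1$ and satisfy $m(a)\le Ca^{1-d/2}$ uniformly. A subsequence converges in $C([0,T];L^1)$, for all $T$, to a regular solution.*

*Proof.* By (6) with $a=1/t$, we have $u,v\le C/t$. Parabolic regularity then bounds all derivatives of $u,v,E$ uniformly on $\mathbb R^d\times[s,T]$, for each $s>0$.

Let $q=2d/(d+1)\le d/2$. By (5), (7) and conservation of mass, $\|u\|_q^q+\|v\|_q^q\le C(1+|\log t|)$. The Hardy–Littlewood–Sobolev inequality $\|E\|_{q'}\le C\|u-v\|_q$ gives

$$\|(u+v)E\|_1\le C(1+|\log t|)^2 .$$

By Duhamel's formula, $u$ and $v$ differ from the corresponding heat flows by at most $Ct^{1/4}$ in $L^1$ for $t\le1$. Testing with a cutoff gives, for $r\ge1$ and $t\le T$,

$$\int_{|x|>2r}(u+v)(t)\le\int_{|x|>r}(u+v)(0)+C_T/r .$$

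The Arzelà–Ascoli theorem now applies, and the equations pass to the limit for $t>0$. ∎

*Proof of Theorem 2.* For data in $L^{d/2}$ we have $m(a)\le Ca^{1-d/2}$, so existence follows from Lemma 4 by approximation.

For uniqueness we follow the scheme of Kato and Brezis [13, 6]. We have $m(a)=o(a^{1-d/2})$ as $a\to\infty$. Taking $a=\theta/t$ in (6), with $\theta$ arbitrarily small, shows that every regular solution satisfies $t\|(u,v)(t)\|_\infty\to0$ as $t\to0$. By (5) and (7), its $L^{d/2}$ norm is bounded. Thus $t^{1/4}\|(u,v)(t)\|_q\to0$ for $q=2d/3$.

Moreover,

$$\|f\,\nabla G*g\|_{d/2}\le C\|f\|_q\|g\|_q,\qquad \|\nabla e^{t\Delta}\|_{L^{d/2}\to L^q}\le Ct^{-3/4}.$$

Let $w$ be the difference of two regular solutions with the same data. Apply Duhamel's formula from time $s$ and let $s\to0$. The linear term vanishes because $w(s)\to0$ in $L^1$. We obtain

$$\sup_{t<T}t^{1/4}\|w(t)\|_q\le o(1)\sup_{t<T}t^{1/4}\|w(t)\|_q\qquad(T\to0).$$

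So $w=0$ for small times, and then for all times by uniqueness in $\mathcal X$. ∎

The next lemma says that, away from the origin, the field has little effect on the slow species. Its constants are independent of $\kappa$ and $\varepsilon$.

**Lemma 5.** *Let $(u,v)$ be a smooth solution of (2) with $u(0),v(0)\le C_0|x|^{-2}$, and let $w=v-e^{\kappa\nu t\Delta}v(0)$. There is $C_*=C_*(d,C_0,\nu)$ such that*

$$
u+v\le C_*|x|^{-2},\qquad |E|\le C_*|x|^{-1}, \tag{8}
$$

$$
|w|\le C_*(\varepsilon t)^{1/4}|x|^{-5/2},\qquad |\nabla G*w|\le C_*(\varepsilon t)^{1/4}|x|^{-3/2}. \tag{9}
$$

*Proof.* We use the elementary bounds

$$
e^{s\Delta}|x|^{-\beta}\le C|x|^{-\beta},\qquad |\nabla G|*|x|^{-\beta}\le C|x|^{1-\beta}\qquad(1<\beta<d). \tag{10}
$$

Here $m(a)\le C_*a^{1-d/2}$. By (5) with $a=r^{-2}$, every ball of radius $r$ carries mass at most $C_*r^{d-2}$. Summing over dyadic shells,

$$
|E(x)|\le C_*\Big(r\sup_{B_r(x)}(u+v)+r^{-1}\Big)\qquad\text{for every }r>0. \tag{11}
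$$

By (6), $u+v\le C_*/(\varepsilon t)$. Hence $|E|\le C_*(\varepsilon t)^{-1/2}$.

*Bound on $v$.* In the time $\tau=\kappa\nu t$, the function $v$ solves a Fokker–Planck equation with unit diffusivity. Since $\varepsilon\le\kappa$, its drift has size $\varepsilon|E|/(\kappa\nu)\le C_*\tau^{-1/2}$. By Aronson's estimate [2] and scaling, the transition density from time $\tau/2$ to time $\tau$ is at most $C_*\tau^{-d/2}e^{-|x-x'|^2/(C_*\tau)}$. On $[0,\tau/2]$, the associated diffusion differs from its Brownian part by at most $C_*\sqrt\tau$. Together these facts give

$$v\le C_*e^{C_*\tau\Delta}v(0)\le C_*|x|^{-2}.$$

*Bound on $u$.* Let $H$ be the maximum of $|x|^2u$ on $\mathbb R^d\times[0,T]$. If $H>\max(C_0,1)$, it is attained at some $t>0$, $x\ne0$. Formula (11) with $r=|x|/(2\sqrt H)$ gives $|E|\le C_*\sqrt H/|x|$. At the maximum point, (4) gives

$$0\le\partial_tu\le H|x|^{-4}\big(C_*+C_*\sqrt H-H\big).$$

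Thus $H\le C_*$, and (8) follows from (11).

*Bound on $w$.* The geometric mean of the two bounds on $E$ gives $|vE|(x,s)\le C_*(\varepsilon s)^{-1/4}|x|^{-5/2}$. By Duhamel's formula and (10),

$$
|w|\le C_*\varepsilon|x|^{-5/2}\int_0^t(\kappa(t-s))^{-1/2}(\varepsilon s)^{-1/4}\,ds\le C_*(\varepsilon t)^{1/4}|x|^{-5/2}.
$$

One more use of (10) completes the proof. ∎

## 3. One switch

In Sections 3–5, the constants $C,c>0$ depend **only on $d$**. Write $x=(y,z)$, where $y=(x_1,x'')\in\mathbb R\times\mathbb R^{d-2}$. Let $A^{(r)}$ denote the closed $r$-neighborhood of a set $A$. Let $V$ be a large parameter, and put

$$L=V^2,\qquad \delta=10^{-5}.$$

### Geometry

Fix a smooth, unit-speed, U-shaped curve $\gamma:\mathbb R\to\{x''=0\}$ as follows. For $|s|\le20$ let $\gamma(s)=se_1$. The curve then turns monotonically through a right angle, with curvature at most $1/10$, and

$$\gamma(s)=be_1+(s-s_1)e_d\qquad\text{for }s\ge s_0 .$$

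Let $\gamma(-s)$ be the reflection of $\gamma(s)$ in $\{x_1=0\}$. The numbers $b\ge20$, $s_0$ and $s_1$ are absolute constants.

Within distance $5$ of the curve, let $s(x)$ be the parameter of the nearest point and $n(x)$ the distance to it. The functions $s$ and $n^2$ are smooth there, and

$$\tfrac23\le|\nabla s|\le2,\qquad \nabla s\cdot\nabla n^2=0,\qquad \tfrac12\Delta n^2\ge d-2\ge1 .$$

Put $S=L+s_1$, and define

$$
\Gamma=\gamma([-S,S]),\quad I_\ell=\{y=0,\ 0\le z\le\ell\},\quad \Sigma=\Gamma\cup I_L,\quad K=\Gamma\cup I_{3L/4}.
$$

Thus $\Sigma$ is a fork with three prongs. Particles will start in the middle prong, in the set

$$\mathcal R=\{|y|\le\delta,\ L/3\le z\le2L/3\}.$$

They descend to the origin and then climb an outer prong to one of the wells $W^\pm=\overline B_1(\gamma(\pm S))$.

### The potential

Fix a smooth $\varphi$ with $\varphi(t)=t$ for $t\le1/2$, $\varphi=1$ for $t\ge2$, and $0\le\varphi'\le1$. Fix a smooth nondecreasing $h$ with $h=-1$ on $(-\infty,5]$ and $h=1$ on $[6,\infty)$. For a constant $M\ge8$, define an even function $P$ and a function $g$ by $P(0)=g(0)=0$ and

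$$
P'(s)=V\varphi\Big(\frac sV\Big)\varphi\Big(\frac{S-s}V\Big)\quad(s\ge0),\qquad g'(z)=V\varphi\Big(\frac{Mz}V\Big).
$$

Set

$$
F=\begin{cases}
-P(s)+\frac M2n^2&\text{if }\operatorname{dist}(x,\Gamma)<5,\\[2pt]
g(z)+\frac12h(z)x_1^2+\frac M2|x''|^2&\text{if }\operatorname{dist}(x,I_L)<5 .
\end{cases}
$$

For large $V$, both formulas equal $\frac12(-x_1^2+M|x''|^2+Mz^2)$ on the overlap.

The function $P''$ is bounded. The function $P'$ is bounded on the curved part of $\Gamma$, and $\nabla^2s=0$ along the straight parts. Also $0\le g''\le M$. Hence $\Delta F\ge M-C$ in both regions, with $C$ independent of $M$. We fix $M=M(d)$ so that

$$
\Delta F\ge0,\qquad |\nabla^2F|\le C,\qquad\text{uniformly in }V. \tag{12}
$$

There is a smooth cutoff $0\le\zeta\le1$, equal to $1$ on $K^{(3)}$ and supported in $\Sigma^{(4)}$, with

$$
|\nabla\zeta|+|\nabla^2\zeta|+|\nabla F\cdot\nabla\zeta|\le C. \tag{13}
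$$

To construct it, mollify the indicators of $\Gamma^{(7/2)}$ and $I_L^{(7/2)}$ at scale $1/2$. Multiply the second by a fixed smooth function of $z/L$ that drops from $1$ to $0$ on $[4/5,9/10]$. Call the results $\zeta_1,\zeta_2$, and take $\zeta=1-(1-\zeta_1)(1-\zeta_2)$.

For the last bound in (13), note that $|\nabla_yF|\le C$ everywhere. Within a bounded distance of the origin or the wells, $|\partial_zF|\le C$. Elsewhere $|\partial_zF|\le V$ and $|\partial_z\zeta|\le C/L$.

### Motion in the switch

**Lemma 6.** *Let $V$ be large, and let $Y:[0,t_1]\to\Sigma^{(4)}$ be a $C^1$ curve with*

$$
\dot Y=-\nabla F(Y)+\xi(t),\qquad|\xi|\le\delta. \tag{14}
$$

*The following statements hold on $[0,t_1]$.*

*(a) Each well is forward invariant. If $Y(0)\in\mathcal R$, then $Y$ stays in $K^{(1)}$, and $z(t)\ge2V$ for $t\le V/4$.*

*(b) For each $\sigma>0$ there are $Z\ge7$ and $C_\sigma$, independent of $V$, with the following property for all large $V$. Suppose that $Y(0)\in\mathcal R$, that $\xi_1\ge0$ whenever $Y\in I_Z^{(1)}$, and that $\xi_1\ge\sigma$ whenever $Y\in I_7^{(1)}$. Then*

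$$
|Y(t)|\ge V\ \text{ if }\ |t-z(0)/V|\ge C_\sigma\log V,\qquad\quad Y(t)\in W^+\ \text{ if }\ t\ge2V.
$$

*The same holds with $-\xi_1$ and $W^-$ in place of $\xi_1$ and $W^+$.*

*Proof.* (a) Near a well, $F=\text{const}+\frac12(z-L)^2+\frac M2n^2$. So the velocity points strictly inward on $\partial W^\pm$.

Let $Y(0)\in\mathcal R$. While $z\ge6$, the equations are

$$\dot x_1=-x_1+\xi_1,\qquad \dot x''=-Mx''+\xi'',\qquad \dot z=-g'(z)+\xi_d .$$

Thus $|x_1|,|x''|\le\delta$, and $z$ decreases. It reaches $2V$ at time $z(0)/V+O(1)$, which exceeds $V/4$. It reaches $6$ after a further time $O(\log V)$.

For $1/4\le z\le6$ we have $\dot z\le-Mz+\delta\le-1$, because $h'\ge0$. This stage lasts at most $6$. During it, $|x''|\le\delta$ and $|x_1|\le7\delta e^6<1/4$.

At the end of this stage $n<1/2$. From then on,

$$
\frac d{dt}\frac{n^2}2\le-Mn^2+\delta n,\qquad \dot s=P'(s)|\nabla s|^2+\xi\cdot\nabla s. \tag{15}
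$$

So $n\le1/2$ and $|s|\le S+\delta$ at all later times. This proves (a).

(b) The passage from $z=Z$ to $z=7$ takes time at least $(2M)^{-1}\log(Z/7)$, and $\dot x_1\ge-x_1$ during it. The passage from $z=7$ to $z=6$ takes time at least $1/(8M)$, and $\dot x_1\ge-x_1+\sigma$ during it. At $z=6$, therefore,

$$x_1\ge\sigma\big(1-e^{-1/(8M)}\big)-\delta\,(7/Z)^{1/(2M)} .$$

Choose $Z$ so that the right side is positive.

From then until $x_1$ reaches $1/2$, the curve lies in $I_7^{(1)}$ and $\dot x_1\ge-h(z)x_1+\sigma$. So $x_1$ stays positive. Once $z$ has reached $1/4$, we have $\dot x_1\ge\sigma$. Hence $s=x_1$ reaches $1/2$ within a further time $1/(2\sigma)$.

On $[1/2,S-1/2]$ we have $P'\ge\min(s,S-s,V/2)\ge1/2$, and (15) gives $\dot s\ge P'/3$. The two intervals $[1/2,2V]$ and $[S-2V,S-1/2]$ are thus crossed in time $O(\log V)$. Between them $\dot s=V+O(\delta)$, and the crossing takes time $V+O(1)$.

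We have $|Y|\ge V$ while $z\ge2V$ on the middle prong, and again once $s\ge2V$. The curve is in $W^+$ when $s=S-1/2$. This happens by the time $2V/3+V+C_\sigma\log V\le2V$.

The last assertion follows because $F$ is even in $x_1$. ∎

## 4. Realizing all the switches with charge of one sign

The slow species is nonnegative, so its potential must be subharmonic. We need this potential to contain a copy of $F$ at every scale $3^k$. In addition, the wells of each copy must lie at a bounded distance from the saddle of the next, uniformly in $L$.

**Proposition 7.** *There is an absolute constant $R\ge7$ such that, with $z_0=(L+3R)/2$, there exists $\Psi\in C^\infty(\mathbb R^d\setminus\{0\})$ satisfying*

$$
\Delta\Psi\ge0,\qquad \Psi(3x)-\Psi(x)=\mathrm{const},\qquad \Psi(z_0e_d+x)=F(x)\ \text{ for }x\text{ near }\Sigma^{(4)}.
$$

*Proof.* We use the regularized maximum $\widetilde\max(p,q)=\frac12(p+q+\vartheta(p-q))$, where $\vartheta$ is smooth and convex and $\vartheta(t)=|t|$ for $|t|\ge1$. It is convex and nondecreasing in each argument. It therefore preserves smoothness and subharmonicity.

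*Step 1: extension of $F$.* Let $U_1$ vanish on $\Sigma^{(4)}$, be harmonic outside it, and tend to $1$ at infinity. It is continuous, because $\Sigma^{(4)}$ is a union of closed balls of radius $4$. The complement of $\Sigma^{(4)}$ is connected, since moving perpendicularly away from the plane of $\Sigma$ increases the distance to $\Sigma$. Thus $U_1>0$ on that complement.

Choose $a>0$ with $U_1\ge2a$ on $\partial\Sigma^{(9/2)}$. For large $A_1$, the function $A_1(U_1-a)$ is below $F-1$ near $\Sigma^{(4)}$ and above $F+1$ near $\partial\Sigma^{(9/2)}$. Define $F_1=\widetilde\max(F,A_1(U_1-a))$ on $\Sigma^{(9/2)}$, and $F_1=A_1(U_1-a)$ elsewhere. Then $F_1$ is smooth and subharmonic on $\mathbb R^d$, and equals $F$ near $\Sigma^{(4)}$.

*Step 2: a self-similar barrier.* Let

$$\omega(r)=\log r+\int_r^\infty e^{-t^2}\,\frac{dt}t,\qquad\text{so that}\qquad\omega'(r)=\frac{1-e^{-r^2}}r .$$

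This extends to a smooth even function, increasing on $[0,\infty)$. Put $c_0=\omega(b+5)$. Fix a smooth function $\beta$ on $[0,1]$ that equals $0$ near $0$, equals $\log3$ near $1$, and satisfies

$$\beta(1/2)=c_0+2+\log3-\omega(0).$$

Define $\alpha=0$ on $[z_0-5,z_0+L+5]$. The adjacent interval $[z_0+L+5,3(z_0-5)]$ has length $3R-20$. On it, let $\alpha$ be $\beta$ composed with the increasing affine map onto $[0,1]$. Extend $\alpha$ to $z>0$ by $\alpha(3z)=\alpha(z)+\log3$, and put $\alpha(z)=\log|z|$ for $z<0$. If $R$ is large, independently of $L$, then $e^{2\alpha}|\alpha''|\le2$ for all $z\ne0$.

Set

$$U(y,z)=\alpha(z)+\omega\big(e^{-\alpha(z)}|y|\big),\qquad U(y,0)=\log|y| .$$

For $y\ne0$, the difference $U-\log|y|$ vanishes to infinite order at $z=0$. So $U$ is smooth away from the origin, and $U(3x)=U(x)+\log3$. With $r=e^{-\alpha}|y|$, direct computation gives

$$\partial_z^2U=(\alpha''+2r^2\alpha'^2)e^{-r^2},\qquad \Delta_yU\ge2e^{-2\alpha}e^{-r^2},$$

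where the second bound uses $d\ge3$. Hence $\Delta U\ge0$.

Let $z_*$ be the midpoint of the interval of length $3R-20$ above, and let

$$\mathcal C=\{|y|<e^{c_0+2},\ z_*/3<z<z_*\}.$$

This cylinder contains $z_0e_d+\Sigma^{(4)}$, on which $U\le c_0$. Since $U\ge\max(\log|y|,\alpha+\omega(0))$, we have $U\ge c_0+2$ on $\partial\mathcal C$. The cylinders $3^k\mathcal C$, $k\in\mathbb Z$, are disjoint.

*Step 3: gluing.* For large $A$, define

$$\Psi=\widetilde\max\big(F_1(\cdot-z_0e_d),\,A(U-c_0-1)\big)\qquad\text{on }\mathcal C .$$

This equals the first argument near $z_0e_d+\Sigma^{(4)}$, and the second near $\partial\mathcal C$. Extend it to all the $3^k\mathcal C$ by $\Psi(3x)=\Psi(x)+A\log3$. Put $\Psi=A(U-c_0-1)$ elsewhere. ∎

Let $\bar v=\Delta\Psi\ge0$. Then $9\bar v(3x)=\bar v(x)$, $\bar v=O(|x|^{-2})$ and $\nabla\Psi=O(|x|^{-1})$. The field $\nabla\Psi+\nabla G*\bar v$ is divergence-free and curl-free in distributions on $\mathbb R^d$, and it decays at infinity. Therefore

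$$
\nabla G*\bar v=-\nabla\Psi. \tag{16}
$$

**From now on, all objects of Section 3 are translated by $x_*=z_0e_d$ and keep their names.** Thus $\Psi=F$ near $\Sigma^{(4)}$. The sets $3^k\Sigma^{(4)}$ are disjoint, and for large $V$,

$$
\Sigma^{(4)}\subset\{0.9z_0\le z\le3z_0\},\qquad \tfrac13W^\pm=\overline B_{1/3}\big(x_*\pm\tfrac b3e_1-Re_d\big). \tag{17}
$$

## 5. The cascade

The parameters are chosen in the following order:

1. a small mass $Q$;
2. a large $V$;
3. a small $\nu$;
4. a large $\Lambda$;
5. a small $\varepsilon_0$.

Put $\eta=1/V$ and $\Theta=2V^3$. We assume $\eta\le Q/16$.

### The data

Choose nonnegative smooth functions $f,f^+,f^-$, each of mass $Q$, supported in $\mathcal R,W^+,W^-$ respectively. We can arrange $f\le C/L\le1$ and $f^\pm\le CQ\le1$. Write $f_k(x)=9^{-k}f(3^{-k}x)$, and define $f_k^\pm$ likewise. These functions have mass $3^{k(d-2)}Q$.

Let $0\le\chi\le1$ be smooth, equal to $1$ on $B_1$, and supported in $B_2$. Define

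$$
u_0=\sum_{k\le0}f_k+u_\infty,\qquad v_0=\chi(x/\Lambda)\,\bar v. \tag{18}
$$

The term $u_\infty$ only serves to make the two masses equal. It is a multiple of $\chi_1(x/\Lambda)$, where $\chi_1\ge0$ is a fixed bump supported in $\{1<|x|<2\}$. The mass of $v_0$ is comparable to $\Lambda^{d-2}$, so the multiple is positive and of order $\Lambda^{-2}$ for large $\Lambda$.

For $N\ge1$ and $\theta\in[0,1]$, consider the $C_c^\infty$ data

$$
\begin{aligned}
u_0^{N,\theta}&=\theta f^+_{-N}+(1-\theta)f^-_{-N}+\sum_{-N<k\le0}f_k+u_\infty,\\
v_0^N&=\big(1-\chi(3^N\Lambda x)\big)v_0 .
\end{aligned} \tag{19}
$$

They are bounded by $C_0|x|^{-2}$, where $C_0$ depends on $V$ but not on $\nu,\Lambda,N,\theta$. As $N\to\infty$, they converge to $(u_0,v_0)$ in $L^p$ for $1\le p<d/2$, uniformly in $\theta$.

In the rest of this section, $(u,v)$ is the smooth solution of (2) with data (19). All estimates are uniform in $N$, $\theta$, $\varepsilon\le\varepsilon_0$ and $\kappa\in[\varepsilon,1]$.

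### Particles

The density $u(t)$ is the distribution of the diffusion

$$dX=E(X,t)\,dt+\sqrt{2\nu}\,d\mathsf B_t ,$$

started from the finite measure $u(0)\,dx$. Here $\mathsf B$ is a standard Brownian motion. A set of particles has a mass, and it generates the field $-\nabla G*\tilde u$, where $\tilde u\le u$ is its density.

Particles starting in $3^k\Sigma^{(4)}$ form **generation $k$**, for $-N\le k\le0$. Those coming from $u_\infty$ are **remote**. At time $t$, a particle of generation $k$ is called:

- **expired**, if $t>9^k\Theta$;
- **good**, if $t\le9^k\Theta$ and $\sup_{s\le t}\sqrt{2\nu}\,|\mathsf B_s|\le3^k\eta$;
- **noisy**, otherwise.

To work **in units $k$** means to apply (3) with $\ell=3^k$. This preserves $\nabla\Psi$, $\bar v$ and the constant $C_0$. In these units, generation $k+j$ has mass $3^{j(d-2)}Q$ and starts in $3^j\Sigma^{(4)}$.

### Choice of $\nu$, $\Lambda$ and $\varepsilon_0$

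Given $Q$ and $V$, we choose the remaining parameters so that the following hold in units $k$, for every $-N\le k\le0$ and $t\le\Theta$.

**(A)** The noisy particles have total mass at most $\eta$.

**(B)** Apart from a set of mass at most $\eta$, the remote particles generate a field of size at most $\eta$ on $\Sigma^{(4)}$.

**(C)** On $\Sigma^{(4)}$, we have $v\le\Delta F+1\le C$ and $|\nabla G*v+\nabla F|\le\eta$.

For (A), the Gaussian maximal inequality bounds the noisy mass by

$$C\sum_{j\in\mathbb Z}3^{j(d-2)}\exp\Big(-c\max(1,9^j)\frac{\eta^2}{\nu\Theta}\Big).$$

This tends to $0$ with $\nu$. We also take $\nu$ so small that $e^{s\Delta}\bar v$ and $e^{s\Delta}\nabla\Psi$ are within $\eta/3$ of $\bar v$ and $\nabla\Psi$ on $\Sigma^{(4)}$, for $s\le\nu\Theta$. The constant $C_*$ of Lemma 5 is now fixed.

For (B), put $\Lambda'=3^{-k}\Lambda\ge\Lambda$. The remote particles start outside $B_{\Lambda'}$ and have mass at most $CC_0\Lambda'^{d-2}$. Those outside $B_{\Lambda'/2}$ generate a field at most $CC_0/\Lambda'$ on $\Sigma^{(4)}$. By (8), their drift is at most $2C_*/\Lambda'$ until they enter $B_{\Lambda'/2}$. For large $\Lambda$, the mass that enters by time $\Theta$ is therefore at most $CC_0\Lambda'^{d-2}e^{-c\Lambda'^2/\Theta}$. Both bounds are below $\eta$ when $\Lambda$ is large.

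For (C), note that in units $k$ we have $0\le v(0)\le\bar v$, and $v(0)=\bar v$ on $\{2/\Lambda\le|x|\le\Lambda\}$. Thus

$$0\le\bar v-v(0)\le CC_0\Lambda^{-1/2}\big(|x|^{-5/2}+|x|^{-3/2}\big).$$

By (10), the heat flow of this difference generates a field at most $\eta/3$ on $\Sigma^{(4)}$ when $\Lambda$ is large. Finally, choose $\varepsilon_0$ so that both bounds in (9) are at most $\eta/3$ on $\Sigma^{(4)}\times[0,\Theta]$. Together with (16) and (12), this gives (C).

### Confinement

Let $\Xi=E+\nabla\Psi$, and put $Y=X-\sqrt{2\nu}\,\mathsf B$. Consider a good particle of generation $k$, in units $k$. Then $|X-Y|\le\eta$. As long as $X\in K^{(2)}$, (12) gives

$$
\dot Y=-\nabla F(Y)+\xi,\qquad|\xi-\Xi(X,t)|\le C\eta. \tag{20}
$$

**Lemma 8.** *If $Q$ is small and $V$ is large, the following hold in units $k$, for every $-N\le k\le0$ and $t\le\Theta$:*

$$u\le C\ \text{ on }K^{(3)},\qquad|\Xi|\le\delta/4\ \text{ on }K^{(2)}.$$

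*Moreover, every good particle of generation $k$ satisfies (14), with $Y\in K^{(1)}$ and $X\in K^{(2)}$.*

*Proof.* We use a continuity argument in the original time variable. Suppose that before some time $t_1\ge0$, the weaker bound $|\Xi|\le\delta/2$ holds on $K^{(2)}$ for every unexpired generation, in its own units. This is vacuous for $t_1=0$.

Take $V$ so large that $C\eta\le\delta/2$ in (20). By Lemma 6(a), good particles have $Y\in K^{(1)}$, so $X$ cannot reach $\partial K^{(2)}$. All good particles are thus confined up to and including time $t_1$.

Fix $k$ and work in units $k$, up to the earlier of that time and $\Theta$. By (17), good particles of generation $k+j$ with $j\ge2$ are at distance at least $c3^jL$ from $\Sigma^{(4)}$. Their total field there is at most

$$C\sum_{j\ge2}3^{j(d-2)}(3^jL)^{1-d}\le\eta .$$

The generations $k+j$ with $j\le1$, the noisy particles and the exceptional set in (B) have total mass at most $CQ$. Using (B) and (C), we obtain

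$$
|\Xi(x)|\le C\Big(r\sup_{B_r(x)}u+Qr^{1-d}+\eta\Big)\qquad(x\in\Sigma^{(4)},\ r>0). \tag{21}
$$

Let $H$ be the maximum of $\zeta^du$ over space and this time interval. Initially $\zeta^du\le1$. If $H>1$, the maximum is attained at a positive time and at a point where $\zeta>0$.

At that point, take $r=c\zeta H^{-1/d}$ in (21). By (13), we have $u\le2^dH\zeta(x)^{-d}$ on $B_r(x)$ if $c$ is small. Hence

$$|\Xi|\le CH^{1-1/d}\zeta^{1-d}.$$

The function $H\zeta^{-d}$ touches $u$ from above at this point. So (4), (13) and (C) give

$$
0\le\partial_tu\le CH\zeta^{-d-2}+CH\zeta^{-d-1}\big(1+H^{1-1/d}\zeta^{1-d}\big)+H\zeta^{-d}\big(C-H\zeta^{-d}\big).
$$

Multiplying by $\zeta^{2d}/H$ yields $H\le C+CH^{1-1/d}$. Thus $H\le C$, and $u\le C$ on $K^{(3)}$.

Now (21) with $r=Q^{1/d}$ gives $|\Xi|\le C(Q^{1/d}+\eta)$ on $K^{(2)}$. Since $\eta\le Q$, we can **fix $Q=Q(d)$** so that this is at most $\delta/4$.

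There are finitely many generations and $\Xi$ is continuous. The weaker bound therefore persists beyond $t_1$, which closes the argument. ∎

Splitting the Coulomb integral at radius $\mu^{1/d}$ gives the following consequence, in units $k$ and for $t\le\Theta$:

$$
\text{any set of particles of mass }\mu\le1\text{ generates a field at most }C\mu^{1/d}\text{ on }K^{(2)}. \tag{22}
$$

### Passing the bit

Say that generation $k$ **selects** the sign $\pm$ if, in units $k$, every good particle of that generation has $Y(t)\in W^\pm$ for $2V\le t\le\Theta$.

**Lemma 9.** *Let $V$ be large and $-N<k\le0$. If generation $k-1$ selects a sign, then generation $k$ selects the opposite sign.*

*Proof.* Suppose generation $k-1$ selects $-$. The other case is the same with $x_1$ reversed. Work in units $k$, with $V/4\le t\le2V$.

*The signal.* In units $k-1$, this time interval is $[9V/4,18V]\subset[2V,\Theta]$. By (17), the good particles of generation $k-1$ lie within distance $1$ of $x_*-\frac b3e_1-Re_d$. By (A), their mass is at least $3^{2-d}Q-\eta\ge cQ$.

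Let $x'$ be the position of such a particle, and let $x\in I_\ell^{(2)}$ with $\ell\ge7$. Then $x_1-x_1'\ge b/3-3\ge1$ and $|x-x'|\le C\ell$. So on $I_\ell^{(2)}$, the first component of their field is at least $4\sigma_\ell$, where

$$\sigma_\ell=c_1Q\ell^{-d},\qquad c_1=c_1(d)>0 .$$

Let $Z$ and $C_\sigma$ be given by Lemma 6(b) with $\sigma=\sigma_7$. These numbers do not depend on $V$. We claim that for $V/4\le t\le2V$,

$$
\Xi_1\ge2\sigma_Z\ \text{ on }I_Z^{(2)},\qquad \Xi_1\ge2\sigma_7\ \text{ on }I_7^{(2)}. \tag{23}
$$

*The errors.* Suppose (23) holds on the possibly empty interval $[V/4,t)$. By Lemma 6(a), no good particle of generation $k$ has $Y\in I_Z^{(1)}$ up to time $V/4$. By (20), for large $V$, all these particles satisfy the hypotheses of Lemma 6(b) on $[0,t]$.

We now bound every contribution to $\Xi(t)$ on $I_Z^{(2)}$ other than the signal.

1. The term $\nabla G*v+\nabla F$ and the non-exceptional remote particles contribute at most $2\eta$, by (B) and (C).

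2. An expired generation $k+j$ has $9^j\Theta<2V$, that is, $3^j<\eta$. So the expired particles have mass at most $2\eta$. Together with the noisy and the exceptional remote particles, they have mass at most $4\eta$. By (22), they contribute at most $C\eta^{1/d}$.

3. By (17), good particles of generation $k+j$, with $j\le-2$ or $j\ge1$, are at distance at least $cL\max(1,3^j)$ from $I_Z^{(2)}$. They contribute at most $CL^{1-d}$ in total.

4. Consider a good particle of generation $k$ within distance $V/2$ of $x_*$. By Lemma 6(b), its initial height lies in a given interval of length $2C_\sigma V\log V$. Since $f\le C/V^2$, such particles have mass at most $CC_\sigma V^{-1}\log V$. By (22), they contribute at most $C(C_\sigma V^{-1}\log V)^{1/d}$. The other good particles of generation $k$ contribute at most $CV^{1-d}$.

The sum of these bounds tends to $0$ as $V\to\infty$. We **fix $V$** so large that the sum is at most $\sigma_Z$ and all earlier largeness conditions hold.

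Then (23) holds at time $t$ with the factor $3$ in place of $2$. By continuity, (23) holds on all of $[V/4,2V]$.

By Lemma 6(b), every good particle of generation $k$ has $Y(2V)\in W^+$. By Lemmas 6(a) and 8, $Y$ stays there as long as the particle is good. ∎

## 6. Proof of Theorem 1

### A continuum of solutions

Fix $\varepsilon\le\varepsilon_0$ and $\kappa\in[\varepsilon,1]$. Let $(u^{N,\theta},v^{N,\theta})$ solve (2) with data (19). Choose a continuous function $0\le\phi\le1$ that equals $1$ on $(W^+)^{(1)}$ and is supported in $(W^+)^{(2)}$. Put

$$O_N(\theta)=\int\phi(x)\,u^{N,\theta}(x,2V)\,dx .$$

Let $N$ be even. If $\theta=1$, generation $-N$ starts in its well $W^+$, so it selects $+$ by Lemmas 6(a) and 8. Applying Lemma 9 $N$ times, generation $0$ selects $+$. Hence

$$O_N(1)\ge Q-\eta\ge3Q/4 .$$

If $\theta=0$, generation $0$ selects $-$. Then only expired, noisy and exceptional remote particles can lie in the support of $\phi$ at time $2V$. Hence

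$$O_N(0)\le4\eta\le Q/4 .$$

The function $O_N$ is continuous, by continuous dependence in $\mathcal X$. For each $q\in[Q/4,3Q/4]$, we can therefore choose $\theta_N$ with $O_N(\theta_N)=q$. By Lemma 4, a subsequence of the corresponding solutions converges to a regular solution of (2). This solution has the data (18) and satisfies

$$\int\phi(x)\,u(x,2V)\,dx=q .$$

Different values of $q$ give different solutions with the same data.

Rescale these to solutions of (1). The scaling (3) multiplies both masses by $\ell^{2-d}$, so we can also normalize the masses to one. The resulting data do not depend on $\kappa$ or $\varepsilon$. In the rest of the proof, constants may depend on all the parameters.

### Properties (a) and (c)

The pointwise bound follows from (6) and (8). By (5) and (7), the solutions and their approximations are uniformly bounded in every $L^p$ with $p<d/2$. Interpolation with the continuity and convergence in $L^1$ gives the rest of (a) and (c).

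### Property (b)

The data have compact support, and $|x||E|\le C$. Testing the approximating equations with powers of $1+|x|^2$ shows that all moments are bounded, locally uniformly in time. Together with the derivative bounds in Lemma 4, this makes $u$ and $v$ Schwartz functions, locally uniformly for $t>0$. The usual integration by parts then gives

$$\mathcal E(t)+\int_s^t\mathcal D=\mathcal E(s)\qquad(0<s<t).$$

The exponent $p=2d/(d+2)$ lies in $(1,d/2)$. Continuity in $L^1\cap L^p$ and the moment bounds imply that the entropies are finite and continuous at $t=0$. The same holds for the field energy, because $\|\nabla G*f\|_2\le C\|f\|_p$. Letting $s\to0$ gives the energy equality.

The continuity equations show that $(u,v)$ is locally absolutely continuous in the weighted Wasserstein metric, with metric speed $|(u,v)'|^2\le\mathcal D$ [1, Theorem 8.3.1].

Finally, fix $t>0$ and put $\psi=G*(u-v)(t)$. Define

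$$\mathcal L(\tilde u,\tilde v)=\int \tilde u\log \tilde u+\frac\kappa\varepsilon\int \tilde v\log \tilde v+\int\psi\,(\tilde u-\tilde v).$$

The field energy is a nonnegative quadratic form, so

$$\mathcal E(\tilde u,\tilde v)-\mathcal E(u,v)\ge\mathcal L(\tilde u,\tilde v)-\mathcal L(u,v).$$

The Hessian of $\psi$ is bounded. For entropy plus a potential with bounded Hessian, the squared local slope is the relative Fisher information [1, §10.4]. For $\mathcal L$ at $(u,v)$, in our metric, this equals $\mathcal D$. Hence $|\partial\mathcal E|^2\le\mathcal D$, and

$$-\frac{d\mathcal E}{dt}=\mathcal D\ge\frac12|(u,v)'|^2+\frac12|\partial\mathcal E|^2\qquad\text{for a.e. }t>0 .$$

This is the definition of a curve of maximal slope. ∎
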